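\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\CC{\mathbb{C}}\def\QQ{\mathbb{Q}}\def\PP{\mathbb{P}}\def\ZZ{\mathbb{Z}}
\def\co{\mathcal{O}}\def\cR{\mathcal{R}}\def\ch{\mathcal{H}}
\def\gr{\mathrm{Gr}}\def\ta{\tilde{\alpha}}\def\tV{\tilde{V}}\def\tB{\tilde{B}}
\def\sing{\mathrm{sing}}\def\SL{\mathrm{SL}}\def\bP{\mathbf{P}}\def\e{\mathbf{e}}

\begin{document}

\title[Degenerations of hypersurfaces]{Degenerations of hypersurfaces:\\ a Jacobian calculus for arbitrary singularities, and the domain of the period map}
\author{Claude}
\date{Autonomous unpublished manuscript}

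\begin{abstract}
We compute the Hodge--Deligne numbers and the monodromy of a general smoothing of a projective hypersurface $X_0\subset\PP^{n+1}$ of degree $d$ with arbitrary singularities, by a limiting form of Griffiths's Jacobian ring. We deduce that the Hodge line bundle falls short of the GIT polarization at $X_0$ by exactly $\max\{0,\frac{n+2}{d}-\ta(X_0)\}$, where $\ta$ is the minimal exponent. This determines the domain of the period map to the Hodge-theoretic Baily--Borel compactification whenever the latter exists, in particular for all $d\geq n+2$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X_0\subset\PP^{n+1}$ ($n\geq1$) be the hypersurface defined by a nonzero form $f$ of degree $d\geq2$, and let $X_t=\{f_t=0\}$ be a smoothing. Two questions arise in any comparison of GIT and Hodge-theoretic compactifications. What is the limiting mixed Hodge structure (LMHS) of $X_t$? And for which $X_0$ does the period map extend? The hard cases of both have non-isolated singularities, and then the total space is singular too.

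For the first question, Kerr and Laza \cite{KL} developed a calculus for $\dim\sing(X_0)=1$ and nodal total spaces, based on the Saito--Siersma--Steenbrink formula. For singular loci of any dimension and smooth total space, they showed that a $k$-log-canonical $X_0$ determines $\gr_F^{p}$ of the LMHS for $p\leq k$ \cite[Thm.~1.6]{KL}; see also \cite{FL}. Related formulas are in \cite{DS} for isolated singularities, and in \cite{MSS} at the level of characteristic classes.

For the second question, Park \cite{Pa1} observed that in the five classical cases (plane quartics and sextics, and cubics of dimension $2,3,4$) the answer is given by the single inequality $\ta(X_0)\geq\frac{n+2}{d}$. He asked what happens in general \cite[Question~8.4]{Pa1}, and recently settled the Calabi--Yau case $d=n+2$ \cite[Thm.~1.2]{Pa2}, which includes a prediction of Laza and O'Grady \cite{LO} for quartic surfaces.

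Here we treat both questions with no restriction on $n$, on $d$, or on the singularities; $X_0$ may even be nonreduced. After recalling Saito's microlocal $V$-filtration in \S\ref{S1}, we show in \S\ref{S2} that its associated graded module, divided by an explicit regular sequence, is the limit of the Jacobian rings of the $X_t$ (Theorem \ref{th-jac}). This gives the Hodge--Deligne diagram of each monodromy eigenspace in terms of a Hilbert series. The result covers all smoothings of $X_0$ in $\PP^{n+1}$ with smooth total space, and the generic pencils of \cite[\S\S5--6]{KL}.

In \S\ref{S3} we apply it to the Hodge line bundle $\lambda$, defined below. Set
\begin{equation}\label{eq-c}
\alpha:=\frac{n+2}{d},\qquad c(X_0):=\max\{0,\,\alpha-\ta(X_0)\}.
\end{equation}
We prove that the natural generator of $\lambda$ has a pole of order exactly $c(X_0)$ along a general pencil (Theorem \ref{th-order}). Hence $\lambda$ agrees with $\co(\alpha)$ near $X_0$ if and only if $\ta(X_0)\geq\alpha$ (Theorem \ref{th-Z}). For $\alpha\leq1$ these statements involve only the log canonical threshold, and are related to the usual canonical bundle formula. For $\alpha>1$ the pair $(\PP^{n+1},\alpha X_t)$ is never log canonical, and that formula is unavailable. We obtain a Hodge-theoretic characterization of $m$-log-canonical hypersurfaces of Calabi--Yau type, and a sharp bound on the singular members of a pencil.

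The final section \S\ref{S4} concerns the compactification on which $\lambda$ is ample. Whenever it exists, the period map is regular precisely where $\ta\geq\alpha$ (Theorem \ref{th-domain}). It exists for all $d\geq n+2$ by \cite{BFMT}. When $d$ divides $n+2$, Park conjectures \cite{Pa1} both that it exists and that the period map is then regular on $\{\ta\geq\alpha\}$. We prove that the first assertion implies the second, together with its converse. We do \emph{not} prove existence for $d<n+2$.

Throughout, $N:=n+2$, $S:=\CC[x_1,\ldots,x_N]=\oplus_kS_k$, and $\e(\beta):=e^{2\pi\mathbf{i}\beta}$. The minimal exponent $\ta(X_0)$ is the smallest root of the reduced local Bernstein--Sato polynomials $\tilde b(-s)$ of $X_0$, and is $\infty$ if $X_0$ is smooth. By \cite{Sa16}, $X_0$ is $m$-log-canonical if and only if $\ta(X_0)\geq m+1$.

\begin{defn}\label{def-P}
Let $g\in S_d$ define a smooth hypersurface $X$, and put $\ch(g):=H^{N-1}(\{g=-1\},\CC)$. Write $P_k\subset\ch(g)$ for the span of the classes $a\,dx/dg$ with $a\in S_k$, and put $\omega(g):=[dx/dg]$. The \emph{Hodge line} is $\lambda:=P_0=\CC\,\omega(g)$.
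\end{defn}

By \cite{Gr,St}, the $P_k$ with $k$ fixed modulo $d$ form the Hodge filtration of one $\mu_d$-eigenspace of $\ch(g)$, and $P_k/P_{k-d}$ is the degree $k$ part of the Jacobian ring of $g$. The nontrivial eigenspaces make up the primitive cohomology of the $d$-fold cyclic cover branched along $X$. The invariant part is $H^n_{\mathrm{pr}}(X)$ up to a Tate twist, and
\begin{equation}\label{eq-F}
F^pH^n_{\mathrm{pr}}(X)=P_{(n+1-p)d-N}.
\end{equation}

\section{The microlocal $V$-filtration of a cone}\label{S1}

On $\tB:=S[\sigma,\sigma^{-1}]$ consider the commuting operators and the filtration
$$\nabla_i:=\partial_i+\sigma\,\partial_if,\qquad\theta:=\sigma\partial_\sigma+\sigma f,\qquad F_p\tB:=\sigma^pS[\sigma^{-1}].$$
(In the notation of \cite{Sa94}, $\sigma=-\partial_t$ and $\theta=-\partial_tt$.) Saito's microlocal $V$-filtration is an exhaustive decreasing filtration $V^\beta\tB$, indexed discretely by $\QQ$. It induces a filtration by ideals $\tV^\beta S$ on $S=\gr^F_0\tB$. Put $M^\beta:=\gr_V^\beta\tB$. We use the following facts.
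\begin{enumerate}
\item[(V1)] Each $V^\beta$ is stable under $x_i$, $\nabla_i$ and $\theta$. Moreover $\sigma^{-1}V^\beta=V^{\beta+1}$, and $\theta+\beta$ is nilpotent on $M^\beta$ \cite{Sa94}.
\item[(V2)] Up to a shift of $F$, $(M^\beta,F)$ is the $\e(-\beta)$-eigensummand of the filtered $D$-module underlying the mixed Hodge module ${}^p\phi_f\QQ_{\CC^N}[N]$. The monodromy filtration $W_\bullet$ of $\theta+\beta$, centered at $0$, is a shift of the weight filtration \cite{Sa88,Sa94}.
\item[(V3)] If $(M,F)$ is a nonzero direct summand of the filtered $D$-module underlying a mixed Hodge module on $\CC^N$, then $\gr^FM$ is a Cohen--Macaulay module of dimension $N$ over $S[\xi_1,\ldots,\xi_N]$, supported on the characteristic variety of $M$ \cite[5.1.13]{Sa88}.
\item[(V4)] The minimal exponent $\gamma$ of the function $f$ on $\CC^N$ is the largest $\beta$ with $\tV^\beta S=S$ \cite[(1.3.8)]{Sa16}. It satisfies $\gamma\leq\alpha$ \cite[Thm.~E(3)]{MP}.
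\end{enumerate}

Give $\sigma$ degree $-d$. Being canonical, $V$ is preserved by the resulting $\CC^*$-action, so all these objects are graded. Our basic object is
\begin{equation}\label{eq-A}
A^\beta:=\gr^FM^\beta=\bigoplus_{j\in\ZZ}\gr_{\tV}^{\beta+j}S,
\end{equation}
graded by the degree in $S$. It depends only on $\beta$ modulo $\ZZ$, and inherits the filtration $W_\bullet$. The symbol $\xi_i$ of $\nabla_i$ acts on it as multiplication by $\partial_if$, raising $j$ by $1$ and the degree by $d-1$.

\begin{lem}\label{l-sep}
For each $k$, we have $\tV^\beta S_k=0$ for $\beta\gg0$.
\end{lem}

\begin{proof}
Let $I=\cap_\beta\tV^\beta S$. The Hilbert series of $S/I$ is the sum of those of the $A^\beta$, $0<\beta\leq1$. By (V3) and (V4), $A^\gamma$ is a nonzero module of dimension $N$ over the positively graded ring $S[\xi]$. So the series has a pole of order $N$ at $1$, and $\dim S/I=N$. As $S$ is a domain, $I=0$.
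\end{proof}

The next lemma is due to Park \cite[Thm.~6.1]{Pa1}; we include a short proof.

\begin{lem}\label{l-cone}
$\gamma=\min\{\alpha,\ta(X_0)\}$. That is, $\gamma=\alpha-c(X_0)$.
\end{lem}

\begin{proof}
Away from its vertex the cone $\{f=0\}$ is smooth over $X_0$, so $\gamma\leq\ta(X_0)$. Suppose the inequality is strict. By (V4), $F_{-1}M^\gamma=0$, so $F_0M^\gamma=\gr^\gamma_{\tV}S$, and this is supported at the origin. The class of $1$ thus generates a nonzero $D$-module supported at the origin. On such a module $\sum_i\nabla_ix_i$ has eigenvalues in $\ZZ_{\leq0}$. But Euler's identity gives $\sum_i\nabla_ix_i\cdot1=(N+d\theta)\cdot1$, so $N-d\gamma\leq0$ by (V1). With (V4), this yields $\gamma=\alpha$.
\end{proof}

\section{The limiting Jacobian ring}\label{S2}

Fix a Whitney stratification of $\sing(X_0)$ such that $\phi_f\QQ$ is constructible with respect to the origin and the cones over the strata. Put $\co:=\CC\{t\}$ and $K:=\co[t^{-1}]$.

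\begin{defn}
An arc $f_t=f+th_t$, with $h_t\in S_d\otimes\co$, is \emph{transversal} if $h:=h_0$ defines a hypersurface transversal to every stratum of $\sing(X_0)$.
\end{defn}

A general pencil through $X_0$ is transversal, by Bertini. So is any arc with smooth total space, since then $\{h=0\}$ misses $\sing(X_0)$.

Set $g_t:=t^{-1}f_t=t^{-1}f+h_t$, which also defines $X_t$. Let $\ch_{\lim}^\beta$ be the $\e(-\beta)$-eigenspace of $T^{\mathrm{ss}}$ on the LMHS of $\ch(g_t)$. It carries the limits of the $P_k$, and the monodromy weight filtration $W_\bullet$ centered at $0$. Write $\gr^P_k:=P_k/P_{k-d}$.

\begin{thm}\label{th-jac}
Let $f_t$ be transversal. Then $X_t$ is smooth for small $t\neq0$, the elements $\xi_i+\partial_ih$ form a regular sequence on each nonzero $\gr^W_wA^\beta$, and
\begin{equation}\label{eq-jac}
\gr^P_k\gr^W_w\ch_{\lim}^\beta\;\cong\;\Big(\gr^W_wA^\beta\Big/\sum_i(\xi_i+\partial_ih)\,\gr^W_wA^\beta\Big)_k.
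\end{equation}
In particular,
\begin{equation}\label{eq-hilb}
\sum_k\dim\big(\gr^P_k\gr^W_w\ch_{\lim}^\beta\big)\,q^k=(1-q^{d-1})^N\sum_k\dim\big(\gr^W_wA^\beta\big)_k\,q^k.
\end{equation}
\end{thm}

By \eqref{eq-F}, the coefficient of $q^{(n+1-p)d-N}$ in \eqref{eq-hilb} is the Hodge--Deligne number $h^{p,n+w-p}$ of the $\e(-\beta)$-eigenspace of the primitive part of $H^n_{\lim}(X_t)$.

\begin{proof}
\emph{Step 1: the regular sequence.} Let $M$ be one of the filtered modules $W_aM^\beta/W_bM^\beta$. Its characteristic variety lies in the union of the conormal spaces of the origin and of the cones over the strata. Suppose it contains a point $(x,-dh(x))$ with $x\neq0$. Then $dh(x)$ vanishes on the tangent space at $x$ of such a cone. This space contains the Euler vector, so $h(x)=0$, and transversality fails at $[x]$. Since also $dh(0)=0$, the $\xi_i+\partial_ih$ form a homogeneous system of parameters for $\gr^FM$. By (V3) they are a regular sequence.

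\emph{Step 2: lattices.} Introduce a variable $z$ of degree $d$, give $t$ degree $0$, and put $\sigma=(tz)^{-1}$. This identifies the Rees module $\oplus_pF_p\tB\,z^p$ with $\cR:=S[t^{\pm1},z]$. Set
$$V^\beta\cR:=\oplus_p(F_p\tB\cap V^\beta\tB)\,z^p.$$
By (V1), this is stable under $t$, $z$, $x_i$ and $z\nabla_i=z\partial_i+t^{-1}\partial_if$, and $tV^\beta\cR=V^{\beta+1}\cR$. From the definitions,
\begin{equation}\label{eq-rees}
V^\beta\cR/zV^\beta\cR=\oplus_jt^{-j}\,\tV^{\beta+j}S,\qquad V^\beta\cR/V^{>\beta}\cR=R_FM^\beta,
\end{equation}
where $R_FM:=\oplus_pF_pM\,z^p$. By Lemma \ref{l-sep} and (V4), each graded piece of the first module is free of finite rank over $\CC[t]$. Since $\cR$ is nonnegatively graded and has no $z$-torsion,
$$L^\beta:=V^\beta\cR\otimes_{\CC[t]}\co$$
is a graded free $\co[z]$-module, finite over $\co$ in each degree. As $V$ is exhaustive, $L^\beta\otimes_\co K=S\otimes K[z]$.

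\emph{Step 3: the Koszul complex.} The operators
$$D_i:=z\partial_i+\partial_ig_t=z\nabla_i+\partial_ih_t$$
commute, are $\co[z]$-linear of degree $d-1$, and preserve $L^\beta$. By \eqref{eq-rees}, $L^\beta/tL^\beta$ has a finite filtration whose quotients are the $z$-torsion-free modules $R_FM^{\beta'}$, $\beta\leq\beta'<\beta+1$. Hence $L^\beta/(t,z)L^\beta$ has a filtration with quotients $A^{\beta'}$, on which $D_i$ acts by $\xi_i+\partial_ih$.

By Step 1, the Koszul complex of the $D_i$ on $L^\beta$ therefore has no higher homology modulo $(t,z)$. By the graded Nakayama lemma, this complex is the direct sum of a split exact complex and one whose differentials vanish modulo $(t,z)$. It is thus a resolution of
$$H^\beta:=L^\beta\big/\textstyle\sum_iD_iL^\beta,$$
and $H^\beta$ is a graded free $\co[z]$-module of finite rank. Now $(H^\beta/zH^\beta)\otimes K$ is the Jacobian ring of $g_t$ over $K$. It is finite dimensional, so $X_t$ is smooth for small $t\neq0$.

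In the same way, for $M$ as in Step 1, the Koszul complex on $R_FM$ resolves a graded free $\CC[z]$-module $H(M)$, with
\begin{equation}\label{eq-HM}
H(M)/zH(M)=\gr^FM\big/\textstyle\sum_i(\xi_i+\partial_ih)\gr^FM.
\end{equation}
The long exact homology sequences give short exact sequences
\begin{gather}
0\to H^{>\beta}\to H^\beta\to H(M^\beta)\to0,\label{eq-s1}\\
0\to H(W_{w-1}M^\beta)\to H(W_wM^\beta)\to H(\gr^W_wM^\beta)\to0.\label{eq-s2}
\end{gather}

\emph{Step 4: the connection.} Set $z=1$. Then $G^\beta:=H^\beta/(z-1)H^\beta$ is an $\co$-lattice in the twisted de Rham cohomology
$$G:=(S\otimes K)\big/\textstyle\sum_i(\partial_i+\partial_ig_t)(S\otimes K),$$
which has the connection $\nabla_t=\partial_t+\partial_tg_t$. Recall the standard horizontal isomorphism of $G$ with the bundle $\ch(g_t)$, obtained by integrating $ae^{g_t}dx$ over the cones on cycles in $\{g_t=-1\}$. Up to sign, it sends $a\in S_k$ to $\Gamma(\frac{k+N}{d})[a\,dx/dg_t]$. So $P_k$ is the image of $S_k\otimes K$; it contains the images of the $S_{k-jd}\otimes K$.

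At $z=1$ we have $\sigma=t^{-1}$, and therefore
$$t\nabla_t=-\theta+t\,\partial_th_t.$$
The last term maps $G^\beta$ into $G^{\beta+1}$. By (V1) and \eqref{eq-s1}, $t\nabla_t$ preserves $G^\beta$, and $t\nabla_t-\beta$ acts on $G^\beta/G^{>\beta}$ as the nilpotent operator $-(\theta+\beta)$. Thus $G^\beta$ is Deligne's lattice with residues in $[\beta,\beta+1)$. By \cite{Sch}, $\ch^\beta_{\lim}=G^\beta/G^{>\beta}$, with the limit Hodge filtration induced by the $P_k\cap G^\beta$.

\emph{Step 5: the filtrations.} Choose a homogeneous $\co[z]$-basis $\{e_a\}$ of $H^\beta$. It is an $\co$-basis of $G^\beta$, and $P_k$ is the $K$-span of those $e_a$ with $\deg e_a\in\{k,k-d,\ldots\}$. Hence
\begin{equation}\label{eq-strict}
P_k\cap G^\beta=H^\beta_k.
\end{equation}
By \eqref{eq-s1}, $H(M^\beta)$ is then the Rees module of $(\ch^\beta_{\lim},P)$.

By \eqref{eq-s2}, the $H(W_wM^\beta)$ define a filtration of $\ch^\beta_{\lim}$ with quotients $H(\gr^W_wM^\beta)/(z-1)$. The operator $\theta+\beta$ lowers it by $2$, and $(\theta+\beta)^w$ maps its $w$-th quotient isomorphically onto its $(-w)$-th, because this is so on $M^\beta$. It is therefore the monodromy weight filtration. All terms of \eqref{eq-s2} are free over $\CC[z]$, so these sequences remain exact modulo $z$. Now \eqref{eq-HM} gives \eqref{eq-jac}, and \eqref{eq-hilb} follows from Step 1.
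\end{proof}

\begin{rem}
The comparison of a twisted de Rham complex with its Koszul limit goes back to Barannikov and Kontsevich. Sabbah \cite{Sab} extended it to coefficients in a mixed Hodge module, and the relation with vanishing cycles is studied in \cite{SS}. Above we apply it with coefficients in $\phi_f\QQ$, and use the positivity of the grading to lift the result to lattices in the family.
\end{rem}

\begin{example}\label{ex-box}
The double-box cubic $X_0\subset\PP^6$ of \cite[\S6]{KL}, in space-time dimension $>4$, is singular along two conics lying in disjoint planes. Its generic transversal type is $A_1$, and $\ta(X_0)=\frac52$ \cite[Rem.~6.1]{KL}. Here $\gamma=\alpha=\frac73$, so $A^{1/2}_0=0$, and \eqref{eq-hilb} identifies the $(-1)$-eigenspace of $F^3H^5_{\lim}$ with $A^{1/2}_2$.

Any jump of $\tV$ below $\frac52$ is supported at the origin, and so lies in $\frac13\ZZ$ by Euler's identity. Hence $\tV^{5/2}S_2=S_2$, while $\tV^{>5/2}S_2$ vanishes on the conics. Restriction of quadrics to the two conics thus gives a quotient of $A^{1/2}_2$ of dimension $10$. This accounts for the ten $(3,2)$-classes found in \cite{KL} from two curves of genus $5$.
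\end{example}

\section{The minimal exponent as an order of pole}\label{S3}

Let $f_t$ be any arc of forms with $X_t$ smooth for $t\neq0$. By Schmid's estimates \cite{Sch}, the Hodge norm satisfies
$$\|\omega(f_t)\|^2\asymp|t|^{-2\rho}\,\big|\log|t|\big|^{w}$$
for some $\rho=\rho(f_t)\in\QQ$ and $w\in\ZZ$. Here $-\rho$ is the order of $\omega(f_t)$ with respect to the Deligne lattices, and $w$ is the level of its leading term in the monodromy weight filtration. Rescaling $x$ identifies $\omega(ug)$ with $u^{-\alpha}\omega(g)$ for $u\in\CC^*$, and $\SL_N$ preserves $dx$. Therefore
\begin{equation}\label{eq-rho}
\rho(t^af_t)=\rho(f_t)+a\alpha,\qquad\rho(B\cdot f_t)=\rho(f_t)\quad\text{for }B\in\SL_N(K).
\end{equation}

\begin{thm}\label{th-order}
If $f_t$ is transversal, then $\rho(f_t)=c(X_0)$, and $w$ is the level of the class of $1$ in $W_\bullet M^\gamma$.
\end{thm}

\begin{proof}
The $D_i$ have positive degree and $\cR$ has no elements of negative degree. So no relation is imposed in degree $0$, that is, $H^\beta_0=L^\beta_0$. By \eqref{eq-rees} and (V4), $1\in L^\beta_0$ if and only if $\beta\leq\gamma$. By \eqref{eq-strict}, $\omega(g_t)$ lies in $G^\gamma$ but not in $G^{>\gamma}$. Since $f_t=tg_t$, we obtain $\rho(f_t)=\alpha-\gamma$, which is $c(X_0)$ by Lemma \ref{l-cone}. The statement on $w$ is the case $k=0$ of \eqref{eq-jac}.
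\end{proof}

We pass to arbitrary arcs by semipositivity. Let $\bP:=\PP(S_d)$, let $\bP^\circ$ be the locus of smooth hypersurfaces, and let $\pi\colon\tilde\bP\to\bP$ be a log resolution of the discriminant which is an isomorphism over $\bP^\circ$. On a Kawamata cover of $\tilde\bP$, the variation $\ch$ is defined away from a normal crossing divisor and has unipotent local monodromy. Its Hodge line extends to a line bundle, compatibly with pullback to curves, and descends to a $\QQ$-line bundle on $\tilde\bP$, still denoted $\lambda$.

As $\lambda$ is the smallest step of the Hodge filtration of an eigenspace, it is nef, and it has degree $0$ on a curve meeting $\bP^\circ$ only if it is flat there (see e.g.~\cite{Br}). The section $\omega$ identifies $\lambda$ with $\co(\alpha)$ over $\bP^\circ$. So
\begin{equation}\label{eq-Z}
\lambda=\pi^*\co(\alpha)(-Z)
\end{equation}
for a $\QQ$-divisor $Z$ supported on the boundary. For an arc with $f_0\neq0$, the number $\rho(f_t)$ is the intersection multiplicity of $Z$ with the lift of the arc.

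\begin{thm}\label{th-Z}
The divisor $Z$ is effective, and
$$\mathrm{Supp}(Z)=\pi^{-1}\{[f]\in\bP\mid\ta(X_0)<\alpha\}.$$
If $f_t$ is any smoothing of $X_0$, and $[f_t]$ has multiplicity $e$ at $t=0$ as an arc in $\bP$, then $\rho(f_t)\geq e\cdot c(X_0)$.
\end{thm}

\begin{proof}
By \eqref{eq-Z}, $-Z$ is $\pi$-nef. Theorem \ref{th-order}, applied at a general point of the discriminant, shows that $\pi_*Z$ is effective. By the negativity lemma \cite[Lem.~3.39]{KM}, $Z$ is effective, and each fiber of $\pi$ is either contained in $\mathrm{Supp}(Z)$ or disjoint from it. The lift of a general line through $[f]$ meets $Z$ over $[f]$ with multiplicity $c(X_0)$, by Theorem \ref{th-order}. This identifies the support.

For the last assertion we may assume that $X_0$ is singular, and that $\pi$ factors through a morphism $\pi_1$ to the blowup of $\bP$ at $[f]$. Let $E$ be the exceptional divisor of this blowup. The coefficient of $Z$ along $E$ is computed by a general line, so equals $c(X_0)$. Thus $Z-c(X_0)\pi_1^*E$ has effective image under $\pi_{1*}$, and its negative is $\pi_1$-nef. By the negativity lemma it is effective. Finally, the lifted arc meets $E$ with multiplicity $e$.
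\end{proof}

For hypersurfaces of Calabi--Yau type, this gives a converse to the constancy statements of \cite[Thm.~1.6]{KL} and \cite{FL}. The direction (i)$\Rightarrow$(ii) below also follows from \cite{FL}.

\begin{cor}\label{cor-cy}
Suppose $n+2=(m+1)d$, and let $\Omega$ be the Euler form on $\PP^{n+1}$. The following are equivalent:
\begin{enumerate}
\item[(i)] $X_0$ is $m$-log-canonical;
\item[(ii)] for every smoothing $f_t$ with unipotent monodromy on $H^n(X_t)$, the class $\mathrm{Res}(\Omega/f_t^{m+1})$ generates the canonical extension of $F^{n-m}H^n_{\mathrm{pr}}(X_t)$;
\item[(iii)] this holds for some such smoothing.
\end{enumerate}
\end{cor}

\begin{proof}
Here $\alpha=m+1$, and by \eqref{eq-F} the residue is a constant multiple of $\omega(f_t)$. It generates the canonical extension if and only if $\rho(f_t)=0$. Now apply Theorem \ref{th-Z}.
\end{proof}

\begin{cor}\label{cor-pencil}
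Let $C$ be a smooth projective curve and $u\colon C\to\bP$ a nonconstant morphism whose image meets $\bP^\circ$. Then
$$\sum_{p\in C}\max\Big\{0,\,1-\frac{d\,\ta(X_p)}{n+2}\Big\}\;\leq\;\deg u^*\co(1),$$
with strict inequality unless the family is isotrivial. In particular, for a pencil with a smooth member the sum is at most $1$.
\end{cor}

\begin{proof}
By \eqref{eq-Z} and Theorem \ref{th-Z},
$$0\leq\deg_C\lambda\leq\alpha\deg u^*\co(1)-\textstyle\sum_pc(X_p).$$
If $\deg_C\lambda=0$, then $\lambda$ is flat. Modulo $P_0$, the derivative of $\omega(f_t)$ is a nonzero multiple of the class of $\partial_tf_t$ in the Jacobian ring. So this class vanishes, and $u(C)\cap\bP^\circ$ lies in one orbit.
\end{proof}

\begin{example}
The bound is attained for every $n$ and $d$. Take $\sum_i(t-a_i)x_i^d$ with distinct $a_i$. This pencil has $N$ singular members, each a cone with $\ta=\frac{N-1}{d}$, and each contributes $\frac1N$.
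\end{example}

\section{The domain of the period map}\label{S4}

From now on $d\geq3$. Put
$$U:=\{[f]\in\bP\mid\ta(X_0)\geq\alpha\}.$$
This set is open and $\SL_N$-invariant. A node has minimal exponent $\frac{n+1}{2}\geq\alpha$, so $U$ contains the general point of the discriminant. By Theorem \ref{th-Z}, $Z$ is $\pi$-exceptional.

Park proved that $U$ consists of semistable points, answering a question of Laza \cite{Pa1}. Theorem \ref{th-Z} recovers this, and shows that the condition descends to the GIT quotient $\overline{M}^{\mathrm{GIT}}$.

\begin{prop}\label{p-sat}
$U$ is the preimage in $\bP^{ss}$ of an open subset $M_U\subset\overline{M}^{\mathrm{GIT}}$.
\end{prop}

\begin{proof}
Let $[f]\in U$. By the Hilbert--Mumford criterion, some one-parameter subgroup $B(t)$ of $\SL_N$ has $f':=\lim_{t\to0}B(t)\cdot f$ in the unique closed orbit of $\overline{\SL_N\cdot f}\subset S_d$. Take $h$ general, and $r$ so large that
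$$f'_t:=B(t)\cdot(f+t^rh)$$
also tends to $f'$. By \eqref{eq-rho} and Theorem \ref{th-Z}, $\rho(f'_t)=\rho(f+t^rh)=0$.

If $f'=0$, write $f'_t=t^af''_t$ with $a>0$ and $f''_0\neq0$. Then $\rho(f''_t)=-a\alpha<0$, contradicting the effectivity of $Z$. So $f$ is semistable, and Theorem \ref{th-Z} gives $[f']\in U$. Since $U$ is open and invariant, it contains every point whose orbit closure contains $[f']$. Thus $U$ is a union of fibers of the quotient map, and its image is open.
\end{proof}

Suppose that $\lambda$ is semiample. Following \cite{BFMT,Pa1}, write $\overline{M}^{\mathrm{BBH}}$ for its ample model and $\tilde\Phi\colon\tilde\bP\to\overline{M}^{\mathrm{BBH}}$ for the associated morphism. The bundle $\lambda$ has degree $0$ on isotrivial families, so $\tilde\Phi$ is constant on the orbits in $\bP^\circ$. It therefore induces rational period maps
$$\Phi\colon\bP\dashrightarrow\overline{M}^{\mathrm{BBH}},\qquad\mathcal{P}\colon\overline{M}^{\mathrm{GIT}}\dashrightarrow\overline{M}^{\mathrm{BBH}}.$$

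\begin{thm}\label{th-domain}
Let $n\geq1$ and $d\geq3$.
\begin{enumerate}
\item[(i)] $U$ is the largest open subset of $\bP$ over which $\lambda$ is the pullback of a $\QQ$-line bundle.
\item[(ii)] If $\lambda$ is semiample, the domains of definition of $\Phi$ and $\mathcal{P}$ are exactly $U$ and $M_U$.
\item[(iii)] If $d\geq n+2$, then $\overline{M}^{\mathrm{BBH}}$ exists, and $\Phi$ is regular at $X_0$ if and only if $(\PP^{n+1},\frac{n+2}{d}X_0)$ is log canonical.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Over $U$ we have $\lambda=\pi^*\co(\alpha)$, by Theorem \ref{th-Z}. Conversely, if $\lambda$ is a pullback over an open set $U'$, then $Z$ is exceptional and $\pi$-numerically trivial there. By the negativity lemma it vanishes over $U'$, and so $U'\subset U$ by Theorem \ref{th-Z}.

(ii) Over $U$, the bundle $\lambda$ is trivial on the connected fibers of $\pi$. So $\tilde\Phi$ contracts them, and descends to the normal variety $U$. Conversely, wherever $\Phi$ is regular, $\lambda$ is a pullback, and (i) applies. By Proposition \ref{p-sat}, $U\to M_U$ is a good quotient, so the invariant morphism $\Phi|_U$ descends to $M_U$. If $\mathcal{P}$ is regular at a point, then $\Phi$ is regular along its preimage, so the point lies in $M_U$.

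(iii) Here $\alpha\leq1$. The pairs $(\PP^{n+1},\alpha X)$ over $\bP^\circ$ form an lc-trivial fibration with effective boundary, whose moduli part is $\lambda$. By the $b$-semiampleness theorem of \cite{BFMT}, the moduli part of such a fibration is semiample on any model to which it descends. Finally, $\mathrm{lct}(\PP^{n+1},X_0)=\min\{1,\ta(X_0)\}$, so the assertion follows from (ii).
\end{proof}

\begin{example}
For cubic sevenfolds $\alpha=3$, so $U$ is the $2$-log-canonical locus. The $3\times3$ determinant is semistable, since its stabilizer acts irreducibly on $\CC^9$. Its Bernstein--Sato polynomial is $(s+1)(s+2)(s+3)$, so $\gamma=2$ and $c(X_0)=1$. The generator $\mathrm{Res}(\Omega/f_t^3)$ of $H^{5,2}(X_t)$ thus has a simple pole along a general pencil, and $\lambda$ does not descend to $\overline{M}^{\mathrm{GIT}}$ at this point. By contrast, the double-box cubic of Example \ref{ex-box} lies in $U$, since $\frac52>\frac73$.
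\end{example}

\end{document}
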